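\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Norm}{Norm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fp}{\mathfrak p}
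\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rb}{\overline{\rho}}

\begin{document}

\title{Darmon's program for almost all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D41, 11F80, 11G10, 11R45}

\begin{abstract}
Darmon's large image conjecture discards the newforms with complex
multiplication that occur in the modular method. It says nothing about the other
newforms, which have had to be computed and eliminated one signature at a time.
For the equations $x^p+y^p=z^r$ and $x^r+y^r=z^p$, with $r\ge5$ any fixed prime,
we eliminate all of them, without computation, for almost all primes $p$.
Darmon's conjecture therefore implies Beal's conjecture in both signatures for
every such $r$ and almost all $p$. For a density one set of coefficients we also
prove, assuming no conjecture, that $Ax^p+By^p=Cz^r$ has no primitive solutions
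for almost all $p$.
\end{abstract}

\maketitle

\section{Introduction}

A solution $(a,b,c)\in\Z^3$ of a \emph{generalized Fermat equation}
$Ax^{n_1}+By^{n_2}=Cz^{n_3}$ is \emph{primitive} if the three terms are coprime,
and \emph{trivial} if $abc=0$. Beal's conjecture predicts that every primitive
solution is trivial when $A=B=C=1$ and all exponents are at least $3$. For each
signature $(n_1,n_2,n_3)$ with $\sum 1/n_i<1$ the primitive solutions are finite
in number \cite{DG}, but few infinite families of signatures have been solved.
Among them are $(p,p,p)$, by Wiles \cite{Wiles}, and $(p,p,2)$ and $(p,p,3)$, by
Darmon and Merel \cite{DM}.

Fix a prime $r\ge5$. This article concerns the equations
\begin{align}
 x^p+y^p&=z^r, \label{eq:ppr}\\
 x^r+y^r&=z^p, \label{eq:rrp}
\end{align}
in which the prime $p$ varies. Let $K=\Q(\zeta_r)^+$ and let $\fp$ be a prime of
$K$ above $p$. The program of Darmon \cite{Darmon}, whose main example is
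\eqref{eq:ppr}, has four steps.

\begin{description}
\item[Step I] Attach to a non-trivial primitive solution an abelian variety $J$
with real multiplication by $K$, such that the representation $\rb_\fp$ on
$J[\fp]$ has bounded conductor.
\item[Step II] Show that $J$ is modular.
\item[Step III] Show that $\rb_\fp$ is absolutely irreducible and lower the
level, so that $\rb_\fp$ arises from a Hilbert newform $f$ in a finite list that
depends only on $r$.
\item[Step IV] Rule out each newform in the list.
\end{description}

The first two steps are now known \cite{Darmon,BCDF,GP,MPV}. For the third, the
program relies on the following conjecture \cite[Conjecture~4.1]{Darmon}.

\begin{conj}\label{conj}
Given a number field $L$ and a totally real field $H$, there is a constant
$C(L,H)$ with the following property. If $\mathcal A/L$ is an abelian variety of
dimension $[H:\Q]$ with
$\End_L(\mathcal A)\otimes\Q=\End_{\overline L}(\mathcal A)\otimes\Q\simeq H$,
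and $\fp$ is a prime of $H$ of norm greater than $C(L,H)$, then the image of the
mod $\fp$ representation of $\mathcal A$ contains $\SL_2(\F_\fp)$.
\end{conj}

The conjecture also settles part of Step IV. Trivial solutions give newforms with
complex multiplication (CM), and a representation with large image cannot arise
from these. Cazorla Garc\'ia, Pacetti and Villagra Torcomian \cite{CPV} recently
made this argument complete and extended it to three distinct exponents.

The newforms without CM remain. As stressed in \cite[\S1.3]{BCDF}, the program
offers no way of discarding them, even if Conjecture~\ref{conj} is granted. For
$r=5$ they have been computed and eliminated, which reduces \eqref{eq:ppr} and
\eqref{eq:rrp} to the conjecture for large $p$; see \cite{CK} and \cite{BCDF}
respectively. As $r$ grows, the spaces of newforms quickly become too large to
compute. The results available for general $r$ impose divisibility conditions on
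the solution \cite{Darmon,BCDF17,FN,Leg}, or insert special coefficients in the
equation \cite{Freitas}. One is led to ask the following.

\begin{question}
Can the newforms without CM be discarded for every $r$, without computing them?
\end{question}

We give a positive answer for almost all exponents. Call a set of primes
\emph{negligible} if, for every $\kappa>0$, it has $O_\kappa(T/(\log T)^\kappa)$
elements up to $T$. A statement holds for \emph{almost all} primes if it holds
outside a negligible set. In particular it then holds on a set of primes of
density one.

\begin{mainthm}\label{thm:A}
Assume Conjecture~\ref{conj}, and let $r\ge5$ be a prime. Then, for almost all
primes $p$, neither $x^p+y^p=z^r$ nor $x^r+y^r=z^p$ has a non-trivial primitive
solution.
\end{mainthm}

The main ingredient is the next theorem, which does not use the conjecture.

\begin{mainthm}\label{thm:B}
Let $r\ge5$ be a prime, and let $f$ be a Hilbert newform over $K$ without CM, of
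parallel weight $2$, trivial character and level dividing a power of $r$
(respectively $2r$). Then, for almost all primes $p$, no non-trivial primitive
solution of \eqref{eq:ppr} (respectively \eqref{eq:rrp}) has a representation
$\rb_\fp$ arising from $f$.
\end{mainthm}

Most equations with coefficients have no trivial solutions. For these, the same
method gives a result free of Conjecture~\ref{conj}.

\begin{mainthm}\label{thm:C}
Let $r\ge5$ be a prime and let $A,B,C$ be pairwise coprime non-zero integers.
Suppose that $AB$ has a prime factor different from $r$, and that there is a
prime $\ell_0$ with
\begin{equation}\label{eq:hyp}
 \ell_0\not\equiv0,1\pmod r,\qquad r\nmid v_{\ell_0}(C),\qquad
 \ell_0\nmid A^2-B^2 .
\end{equation}
Then, for almost all primes $p$, there are no primitive solutions to
\begin{equation}\label{eq:coef}
 Ax^p+By^p=Cz^r .
\end{equation}
\end{mainthm}

The hypotheses hold for $100\%$ of the pairwise coprime triples $(A,B,C)$, since
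each large prime $\ell_0\not\equiv1\pmod r$ satisfies \eqref{eq:hyp} with
probability $\gg1/\ell_0$, independently of the others.

The proofs use auxiliary primes $\ell=kp+1$. The idea goes back to Sophie Germain
and was combined with the modular method by Kraus \cite{Kraus}. Modulo $\ell$,
the ratio $(a/b)^p$ attached to a solution of \eqref{eq:ppr} is a $k$-th root of
unity. Hence $f$ has the same Frobenius trace at $\ell$ as one of $k$ explicit
varieties. In Kraus's method one checks by computer, for each $p$, that this fails
for some $\ell$. We instead lift these varieties to characteristic zero, where
they are the fibres of the Frey family at roots of unity and do not depend on $p$.
The reduction at $2$ tells each of them apart from $f$. Following Serre
\cite{Serre}, we then use the Chebotarev theorem to show that equal traces are
rare, uniformly in $k$. For \eqref{eq:rrp} we use a simpler count of prime factors
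of norms, in the manner of Adleman and Heath-Brown \cite{AHB}.

Two analytic theorems from recent preprints are essential: a zero-free half-plane
for Hecke $L$-functions \cite{Liu}, and the existence of a small prime congruent
to $1$ modulo almost every integer \cite{Shifted}. They are stated in
\S\ref{sec:analytic}, and all three theorems above depend on them. The method has
two limitations. It does not reach every large $p$. It also does not apply to
three distinct prime exponents, where there is no substitute for the ratio
$(a/b)^p$.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects what we need on Frey varieties and on the
distribution of primes. In Section~\ref{sec:elim} we prove the key result,
Theorem~\ref{thm:key}, which contains Theorem~\ref{thm:B}. In
Section~\ref{sec:proofs} we deduce Theorems~\ref{thm:A} and~\ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

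Throughout, $\zeta=\zeta_r$ and $g=(r-1)/2=[K:\Q]$. We write $G_L$ for the
absolute Galois group of a number field $L$, and $\Nm\mu$ for the norm of a prime
$\mu$. We treat the three equations together, always under the hypotheses of
Theorem~\ref{thm:C} in the case of \eqref{eq:coef}. Put
\[
 N=r\ \text{ for \eqref{eq:ppr}},\qquad N=2r\ \text{ for \eqref{eq:rrp}},\qquad
 N=|rABC|\ \text{ for \eqref{eq:coef}},
\]
and $A=B=C=1$ for \eqref{eq:ppr}. From now on a \emph{solution} is a non-trivial
primitive solution. Every solution has $|ab|>1$; for \eqref{eq:coef} this is
because $\ell_0$ divides $C$ but not $A\pm B$.

\subsection{Frey varieties}

Let $\mathcal A$ be an abelian variety of dimension $g$ over a number field $L$,
with an action of $\Om_K$ defined over $L$. For each prime $\fm$ of $K$ it has a
representation $\rho_{\mathcal A,\fm}\colon G_L\to\GL_2(K_\fm)$ with cyclotomic
determinant, and we write $\rb_{\mathcal A,\fm}$ for the action on
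$\mathcal A[\fm]$. At a prime $\mu$ of good reduction, the trace of Frobenius is
an element $a_\mu(\mathcal A)\in\Om_K$ whose conjugates have absolute value at
most $2\sqrt{\Nm\mu}$. At a prime of multiplicative (that is, totally toric)
reduction we put $a_\mu(\mathcal A)=\pm(\Nm\mu+1)$, according as the torus is
split or not. This is again the trace of a Frobenius element.

Let $D(x,w)\in\Z[x,w]$ be defined by $D(u+v,uv)=u^r+v^r$. We have
\[
 D(x,1)+2=(x+2)P(x)^2,\qquad P(x)=\prod_{j=1}^g(x+\zeta^j+\zeta^{-j}).
\]
For $t\ne0,1$ let $J_t$ be the Jacobian of Darmon's curve $C_r^+(t)$, given by
$y^2=(x+2)(D(x,1)+2-4t)$. Substituting $y=2Y+(x+2)P(x)$ gives the model
\begin{equation}\label{eq:model}
 Y^2+(x+2)P(x)\,Y+t(x+2)=0 .
\end{equation}
The family $J_t$ has an action of $\Om_K$ defined over $K(t)$, and $\Gal(K/\Q)$
acts on these endomorphisms in the natural way \cite[\S1.3]{Darmon}. The next
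lemma is essentially in \cite{Darmon}. We include a proof because we need it over
arbitrary number fields and at the prime $2$.

\begin{lemma}\label{lem:red}
Let $L\supset K$ be a number field, let $t\in L\setminus\{0,1\}$, and let
$\mu\nmid r$ be a prime of $L$ with normalized valuation $v$. Let $\fm$ be a prime
of $K$ whose residue characteristic differs from that of $\mu$.
\begin{enumerate}
\item[(a)] If $v(t)=v(1-t)=0$, then $J_t$ has good reduction at $\mu$. The
reduction, with its $\Om_K$-action, depends only on $t\bmod\mu$. It is ordinary
if $\mu\mid2$.
\item[(b)] If $v(t)<0$ and $r\mid v(t)$, then $J_t$ has good reduction at $\mu$.
The reduction is the Jacobian of $W^2+X^{g+1}W+uX=0$ for some $u\ne0$. It has
$2$-rank zero if $\mu\mid 2$.
\item[(c)] If $v(t)<0$ and $r\nmid v(t)$, then $J_t$ has potentially good
reduction at $\mu$, and the image of inertia under $\rho_{J_t,\fm}$ is a subgroup
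of $\SL_2(K_\fm)$ of order $r$.
\item[(d)] If $n=\max\{v(t),v(1-t)\}>0$, then $J_t$ has multiplicative reduction
at $\mu$. The image of inertia under $\rb_{J_t,\fm}$ is generated by a conjugate
of $\gamma^n\bmod\fm$, where $\gamma$ is the non-trivial unipotent local monodromy
of the family at $0$ or at $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In odd characteristic different from $r$, the critical values of $D(x,1)$ are
$\pm2$, so \eqref{eq:model} is smooth for $t\ne0,1$. In characteristic $2$ it is
smooth at infinity, and a singular point must lie above a root of $xP(x)$. The
point above $0$ is singular only for $t=0$. The point above a root $\omega$ of $P$
is singular only for $t=\omega^3P'(\omega)^2$, and differentiating the identity
$P(z+z^{-1})=(z^r+1)/(z^g(z+1))$ shows that this value is $1$. So $J_t$ is an
abelian scheme over the normal ring $\Om_K[t,1/(rt(1-t))]$, and the action of
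$\Om_K$ extends to it. In characteristic $2$ the curve is a double cover of the
line with $g+1$ branch points, so its $2$-rank is $g$ by the Deuring--Shafarevich
formula. This proves (a).

If $t=u/c^r$, with $u$ a unit and $v(c)>0$, the substitution $X=cx$, $W=c^{g+1}Y$
turns \eqref{eq:model} into
\[
 W^2+(X+2c)\,c^gP(X/c)\,W+u(X+2c)=0 .
\]
Its reduction is the smooth curve in (b), which has a single branch point in
characteristic $2$. This proves (b). In case (c), take $c=t^{-1/r}$. Inertia then
acts on the special fibre through the group of order $r$ generated by
$(X,W)\mapsto(\zeta X,\zeta^{g+1}W)$. This automorphism commutes with $\Om_K$ and
is non-trivial on the Jacobian. Its characteristic polynomial on the $\fm$-adic
Tate module does not depend on $\fm$, and (c) follows.

The fibres of \eqref{eq:model} at $t=0$ and $t=1$ are nodal curves with rational
components, in every characteristic other than $r$. This gives the multiplicative
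reduction in (d), and shows that $\gamma$ is a non-trivial unipotent. The
description of inertia is Abhyankar's lemma, applied to the $\fm$-torsion of the
abelian scheme above.
\end{proof}

To a solution $(a,b,c)$ of \eqref{eq:ppr} or \eqref{eq:coef} we attach
\[
 J=J_t,\qquad t=\frac{Aa^p}{Cc^r}=\frac{Aa^p}{Aa^p+Bb^p}.
\]
By Lemma~\ref{lem:red}, at a prime $\lambda\nmid N$ of $K$ the reduction of $J$ is
multiplicative if $\lambda\mid ab$, and good otherwise. To a solution of
\eqref{eq:rrp} we attach the Jacobian $J$ of Kraus's curve
\begin{equation}\label{eq:kraus}
 y^2=D(x,-ab)+b^r-a^r .
\end{equation}
It too has an action of $\Om_K$ defined over $K$, with the natural action of
$\Gal(K/\Q)$. At $\lambda\nmid N$ its reduction is multiplicative if
$\lambda\mid c$, and good otherwise \cite[\S3, \S5]{BCDF}. In all cases $J$ is
defined over $\Q$, and therefore
\begin{equation}\label{eq:equiv}
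 a_{\sigma\lambda}(J)=\sigma(a_\lambda(J))\qquad
 \text{for }\sigma\in\Gal(K/\Q)\text{ and }\lambda\nmid N .
\end{equation}

Write $\rb_\fp=\rb_{J,\fp}$. By a \emph{newform} we mean a Hilbert newform $f$
over $K$ of parallel weight $2$, trivial character and level dividing a power of
$N$, with eigenvalues $a_\lambda(f)\in\overline\Q$. We say that $\rb_\fp$
\emph{arises from} $f$ if its semisimplification is isomorphic to $\rb_{f,\fP}$
for a prime $\fP$ of $\overline\Q$ above $\fp$. We say that $\rb_\fp$ has
\emph{large image} if its image contains a conjugate of $\SL_2(\F_p)$.

\begin{thm}\label{thm:lower}
For each of the three equations there is a finite set $\mathcal F$ of newforms
without CM with the following property. If $p$ is large enough and the
representation $\rb_\fp$ of a solution has large image, then it arises from some
$f\in\mathcal F$.
\end{thm}

\begin{proof}
The variety $J_t/K$ is modular for all $t\in\Q$ outside
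$\{0,1,2^{\pm1},4^{\pm1},(4/3)^{\pm1}\}$, by \cite[Theorem~A(1) and \S1.4]{MPV}.
These values do not occur for large $p$, since $|ab|>1$. The Jacobian of
\eqref{eq:kraus} is modular by \cite[\S4]{BCDF}. The representation $\rb_\fp$ is
unramified outside $Np$ and finite at the primes above $p$; see
\cite[\S1]{Darmon}, \cite[\S7]{BCDF} and \cite{GP}. Its conductor exponents at the
primes dividing $N$ are bounded in terms of $r$ \cite{BK}. As its image is large,
it is absolutely irreducible on $G_{K(\zeta_p)}$. Level lowering
\cite[Th\'eor\`eme~3.2.2]{BD} shows that it arises from a newform of bounded level.
This form has no CM, because the residual representations of a CM form have
solvable image.
\end{proof}

\subsection{Distribution of primes}\label{sec:analytic}

The first input is the main theorem of \cite{Liu}, which extends the quasi-Riemann
hypothesis of \cite{OAI} to all number fields. We do not need the value of the
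constant.

\begin{thm}\label{thm:qrh}
There is an absolute constant $\theta\in[1/2,1)$ such that no Hecke $L$-function
of a finite order character of a number field has a zero with
$\operatorname{Re}s>\theta$.
\end{thm}

The second is a weak form of \cite[Corollary~37]{Shifted}.

\begin{thm}\label{thm:small}
Let $\delta,\kappa>0$. For all but $O_{\delta,\kappa}(T/(\log T)^\kappa)$ positive
integers $h\le T$ there is a prime $\ell\equiv1\pmod h$ with
$\ell\le h^{1+\delta}$.
\end{thm}

We use Theorem~\ref{thm:qrh} through the following upper bound, obtained by the
method of Lagarias and Odlyzko \cite{LO}. Let $n_M$ and $d_M$ denote the degree
and the absolute value of the discriminant of a number field $M$.

\begin{lemma}\label{lem:cheb}
Let $M/L$ be a Galois extension of number fields with group $G$, and let
$\mathcal C\subset G$ be stable under conjugation. The number of primes of $L$
that are unramified in $M$, have norm at most $X$ and have Frobenius in
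$\mathcal C$ is
\[
 \ll\frac{|\mathcal C|}{|G|}\Bigl(X+X^\theta(\log d_M+n_M)\Bigr),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may assume that $\mathcal C$ is the class of one element $\tau$, of order $n$.
Let $E$ be the fixed field of $\tau$. The characters $\chi$ of
$\langle\tau\rangle$ are Hecke characters of $E$, and the conductors $Q_\chi$ of
their $L$-functions have product $d_M$. Put $w(u)=ue^{-u}$ and, for $Y\ge1$,
\[
 S_\chi=\sum_{\nu}\sum_{j\ge1}\chi(\nu)^j\,w(\Nm\nu^j/Y)\log\Nm\nu
 =-\frac1{2\pi i}\int_{(2)}\frac{L'}{L}(s,\chi)\,\Gamma(s+1)Y^s\,ds,
\]
where $\nu$ runs over the primes of $E$. Move the contour to
$\operatorname{Re}s=-1/2$. At height $u$, both $L'/L$ on this line and the number
of zeros in a strip of height one are $O(\log Q_\chi+n_E\log(|u|+2))$, by
\cite[\S5, \S6]{LO}. Theorem~\ref{thm:qrh} and the decay of $\Gamma$ give
\[
 S_\chi=\delta_\chi Y+O\bigl(Y^\theta(\log Q_\chi+n_E)\bigr),
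\]
where $\delta_\chi$ is $1$ for the trivial character and $0$ otherwise. Hence
\[
 \frac1n\sum_\chi\overline{\chi}(\tau)S_\chi\ll
 \frac1n\Bigl(Y+Y^\theta(\log d_M+n_M)\Bigr).
\]
Every pair $(\nu,j)$ contributes a non-negative amount to the left side. Each
prime of $L$ with Frobenius class $\mathcal C$ lies below $|G|/(n|\mathcal C|)$
primes $\nu$ that have the same norm and Frobenius $\tau$. If this norm is in
$(Y/2,Y]$, each of them contributes $\gg1$. Summing over $Y=X,X/2,X/4,\dots$
proves the lemma.
\end{proof}

\section{Elimination of newforms without complex multiplication}\label{sec:elim}

Fix one of the three equations and a newform $f$ without CM. Let $\mathcal P(f)$
be the set of primes $p$ for which there are a solution with exponent $p$ and a
prime $\fp\mid p$ such that $\rb_\fp$ arises from $f$.

\begin{thm}\label{thm:key}
The set $\mathcal P(f)$ is negligible.
\end{thm}

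For \eqref{eq:ppr} and \eqref{eq:rrp} this is Theorem~\ref{thm:B}. There is
nothing to prove if $\mathcal P(f)$ is finite, so \emph{we assume in this section
that $\mathcal P(f)$ is infinite}. Implied constants may depend on $f$ and on the
equation.

\subsection{The eigenvalues of the newform}

We first transfer some local properties from the Frey varieties to $f$.

\begin{lemma}\label{lem:f}
The following statements hold.
\begin{enumerate}
\item[(a)] For $\lambda\nmid N$ we have $a_\lambda(f)\in\Om_K$, and its conjugates
have absolute value at most $2\sqrt{\Nm\lambda}$.
\item[(b)] If $p\nmid N$ and the representation $\rb_\fp$ of a solution arises
from $f$, then $a_\lambda(J)\equiv a_\lambda(f)\pmod{p\Om_K}$ for all
$\lambda\nmid Np$.
\item[(c)] For \eqref{eq:ppr}: if $\lambda\mid2$, then $a_\lambda(f)$ lies in
every prime of $K$ above $2$.
\item[(d)] For \eqref{eq:coef}: if $\lambda\mid\ell_0$ and $\fm\nmid\ell_0$, then
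the image of inertia at $\lambda$ under $\rho_{f,\fm}$ is a subgroup of $\SL_2$ of
order $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a rational prime $\ell\nmid N$ and let $p\in\mathcal P(f)$ be large in terms
of $\ell$, with corresponding variety $J$. For $\lambda\mid\ell$, the difference
$a_\lambda(J)-a_\lambda(f)$ is divisible by $\fP$. It also lies in a finite set
that does not depend on $p$, so it is zero. The Ramanujan bound \cite{Blasius}
gives $a_\lambda(f)\ne\pm(\Nm\lambda+1)$, so $J$ has good reduction at $\lambda$.
This proves (a). By \eqref{eq:equiv}, it also shows that
$a_{\sigma\lambda}(f)=\sigma(a_\lambda(f))$ for all $\lambda\nmid N$ and all
$\sigma$.

In (b), we have $a_\lambda(J)\equiv a_\lambda(f)\pmod\fp$ for all
$\lambda\nmid Np$. Applying $\sigma$ to the congruence at $\sigma^{-1}\lambda$
gives the same congruence modulo $\sigma\fp$. As $p$ is unramified in $K$, it
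holds modulo $p\Om_K$.

For (c), take $\ell=2$ in the first paragraph. Good reduction means that $ab$ is
odd, so $c$ is even. By Lemma~\ref{lem:red}(b) the reduction of $J$ has $2$-rank
zero. Thus its Frobenius eigenvalues have positive valuation at every place
above~$2$.

For (d), a solution has $v_\lambda(t)=-v_{\ell_0}(C)-rv_{\ell_0}(c)$, which is
negative and prime to $r$. By Lemma~\ref{lem:red}(c), the image of inertia under
$\rb_{f,\fP}$ has order $r$ and is not scalar, for infinitely many $p$. The
Weil--Deligne representation of $f$ at $\lambda$ is independent of the
coefficient prime \cite{Carayol,Taylor}. Its restriction to inertia cannot be
scalar, so its monodromy operator is zero and inertia has finite image. This
finite group injects modulo $\fP$ for large $p$, so it has order $r$.
\end{proof}

Let $m\equiv1\pmod r$ be a prime and let $\fm\mid m$ be a prime of $K$. By
Lemma~\ref{lem:f}(a) we may take $\rb_{f,\fm}$ with values in $\GL_2(\F_m)$.
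Since $f$ has no CM, its image contains $\SL_2(\F_m)$ for all large $m$
\cite[Proposition~3.8]{Dimitrov}. This group is perfect, so for large $m$
\begin{equation}\label{eq:big}
 \rb_{f,\fm}(G_L)\supset\SL_2(\F_m)\qquad
 \text{for every abelian extension }L/K .
\end{equation}

\subsection{Coincidences of Frobenius traces}

Let $L/K$ be a finite abelian extension. For a prime $\mu\nmid N$ of $L$, let
$a_\mu(f)\in\Om_K$ be the trace of Frobenius at $\mu$ in the compatible system of
$f$, and let $b_\mu(f)$ be the trace of its $2r$-th power. Define
$b_\mu(\mathcal A)$ in the same way for an abelian variety $\mathcal A/L$ of
dimension $g$ with an action of $\Om_K$.

Let $\mathcal E(\mathcal A)$ be the set of rational primes $\ell\nmid N$ for which
there is a prime $\mu$ of $L$ of norm $\ell$, of good reduction for $\mathcal A$,
such that
\[
 b_\mu(f)=b_\mu(\mathcal A)\qquad\text{or}\qquad a_\mu(f)=\pm2 .
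\]
The first equality holds in particular if $a_\mu(f)=a_\mu(\mathcal A)$. We say
that a positive integer $R$ \emph{separates} $\mathcal A$ from $f$ if:
\begin{itemize}
\item $L/\Q$ is unramified, and $\mathcal A$ has good reduction, outside $R$;
\item for every large prime $m\equiv1\pmod r$ with $m\nmid R$, and every
$\fm\mid m$, the homomorphisms $G_L\to\PGL_2(\F_m)$ defined by
$\rb_{\mathcal A,\fm}$ and $\rb_{f,\fm}$ are not conjugate.
\end{itemize}
Here ``large'' means large enough for \eqref{eq:big}, a condition that depends
only on $f$.

\begin{prop}\label{prop:count}
Fix $c_0>0$. Let $y$ be sufficiently large and let $X\ge y^{30/(1-\theta)}$.
Suppose that $[L:K]\le y$ and that $\mathcal A/L$ is separated from $f$ by an
integer $R$ with $\log R\le c_0y$. Then
\[
 \#\{\ell\in\mathcal E(\mathcal A):\ell\le X\}\ll X/y^3 .
\]
The implied constant and the lower bound for $y$ may depend on $c_0$, but not on
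$L$ or $\mathcal A$.
\end{prop}

\begin{proof}
There are $\gg y^3/\log y$ primes $m\equiv1\pmod r$ in $[y^3,2y^3]$, while $R$ has
$O(y)$ prime factors. Choose such an $m\nmid R$ and a prime $\fm\mid m$. Let
\[
 G\subset\GL_2(\F_m)\times\GL_2(\F_m)
\]
be the image of $G_L$ under $(\rb_{\mathcal A,\fm},\rb_{f,\fm})$, and let $H_1$
and $H_2$ be its projections. Write $PH_i$ for the image of $H_i$ in
$\PGL_2(\F_m)$.

\medskip
\noindent{\bf Claim:} $G$ contains $\{1\}\times\SL_2(\F_m)$.

\smallskip
\noindent\emph{Proof of the Claim.} The group $\{h:(1,h)\in G\}$ is normal in
$H_2$, which contains $\SL_2(\F_m)$ by \eqref{eq:big}. So it either contains
$\SL_2(\F_m)$ or consists of scalars. Suppose the latter. Then $G$ defines a
surjection $H_1\to PH_2$. The commutator subgroup of $H_1$ lies in $\SL_2(\F_m)$
and maps onto $\PSL_2(\F_m)$, so it equals $\SL_2(\F_m)$. The scalars in $H_1$ map
into the centre of $PH_2$, which is trivial. We obtain a surjection
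$PH_1\to PH_2$, where each group is $\PSL_2(\F_m)$ or $\PGL_2(\F_m)$. Such a
surjection is an isomorphism, and since $m$ is prime it is conjugation by an
element of $\PGL_2(\F_m)$. This contradicts the choice of $m$, and the Claim
follows.

\medskip
Let $\mathcal C$ be the set of $(h_1,h_2)\in G$ with
$\tr(h_2^{2r})=\tr(h_1^{2r})$ or $\tr h_2=\pm2$. On a coset of
$\{1\}\times\SL_2(\F_m)$, both $h_1$ and $\det h_2$ are constant, and
$\tr(h_2^{2r})$ is a monic polynomial of degree $2r$ in $\tr h_2$. So membership
in $\mathcal C$ allows at most $2r+2$ values of $\tr h_2$. Each value is taken by
at most $m^2+m$ of the $m^3-m$ elements of the coset. Hence
\[
 |\mathcal C|/|G|\le(2r+2)/(m-1)\ll y^{-3}.
\]

Let $M/L$ be the extension with group $G$. Then $n_M\le gy\,m^8\ll y^{25}$, and
$M/\Q$ is unramified outside $mNR$. Hensel's bound for the different
\cite[\S1]{Serre} gives
\[
 \log d_M\le n_M\sum_{q\mid mNR}(\log q+\log n_M)\ll y^{27},
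\]
where $q$ runs over primes. Thus $X^\theta(\log d_M+n_M)\ll X$. If
$\ell\in\mathcal E(\mathcal A)$ does not divide $mNR$, then some prime of $L$ of
norm $\ell$ has Frobenius in $\mathcal C$. By Lemma~\ref{lem:cheb} there are
$O(X/y^3)$ such primes $\ell\le X$. The $O(y)$ primes dividing $mNR$ are absorbed
in this bound.
\end{proof}

Let $J_{\mathrm{cm}}/K$ be the Jacobian of $y^2=x^r+1$. It has complex
multiplication by $\Z[\zeta]$, so it carries $g$ actions of $\Om_K$, which differ
by $\Gal(K/\Q)$. Let $\mathcal E_{\mathrm{cm}}$ be the union of the $g$
corresponding sets $\mathcal E(J_{\mathrm{cm}})$. The residual representations of
$J_{\mathrm{cm}}$ have solvable image, so $2r$ separates it from $f$. Under the
conditions of Proposition~\ref{prop:count}, we get
\begin{equation}\label{eq:cm}
 \#\{\ell\in\mathcal E_{\mathrm{cm}}:\ell\le X\}\ll X/y^3 .
\end{equation}

\subsection{Frey varieties at roots of unity}

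Consider \eqref{eq:ppr} or \eqref{eq:coef}. For each $d\ge1$, excluding $d=2$ in
the case of \eqref{eq:ppr}, fix a primitive $d$-th root of unity $\eta_d$ and put
\[
 L_d=K(\eta_d),\qquad t_d=\frac{A\eta_d}{A\eta_d+B},\qquad
 \mathcal A_d=J_{t_d}/L_d .
\]
The denominator is non-zero; for \eqref{eq:coef} this is because $A^2\ne B^2$.

\begin{prop}\label{prop:sep}
The variety $\mathcal A_d$ is separated from $f$ by an integer $R_d$ with
$\log R_d\ll d$.
\end{prop}

\begin{proof}
Write $\eta=\eta_d$ and $R'=2Nd\,|\Norm_{\Q(\eta)/\Q}(A\eta+B)|$, so that
$\log R'\ll d$. Outside $R'$, the field $L_d$ is unramified and $\mathcal A_d$ has
good reduction, by Lemma~\ref{lem:red}(a). It remains to distinguish the
projective representations. We will use that a subgroup of $\SL_2$ of order $r$
has non-trivial image in $\PGL_2$ modulo any prime not dividing $r$.

\medskip
\noindent\emph{Case 1: equation \eqref{eq:ppr}, with $d$ not a power of $2$.}
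Let $\mu$ be a prime of $L_d$ above $2$. Then $1+\eta$ is a unit at $\mu$, and so
are $t_d$ and $1-t_d$. By Lemma~\ref{lem:red}(a), $\mathcal A_d$ has good ordinary
reduction at $\mu$. At any place above $2$, exactly one of each pair
$\alpha,\Nm\mu/\alpha$ of Frobenius eigenvalues is then a unit. Hence
$a_\mu(\mathcal A_d)$ lies in no prime above $2$. By Lemma~\ref{lem:f}(c), on the
other hand, the Frobenius eigenvalues of $f$ at $\mu\cap K$ have positive
valuation at all places above $2$. So $a_\mu(f)$ lies in every prime above $2$.
Therefore
\[
 \Delta=\Norm_{K/\Q}\bigl(a_\mu(\mathcal A_d)^2-a_\mu(f)^2\bigr)
\]
is a non-zero integer. Since $|\Delta|\le(4\Nm\mu)^g$ and $\Nm\mu\le2^{gd}$, we
have $\log|\Delta|\ll d$. Suppose that $m\nmid R'$ and that the projective
representations modulo $\fm$ are conjugate. Comparing $\tr^2/\det$ at the
Frobenius of $\mu$ gives $m\mid\Delta$. So we may take $R_d=R'|\Delta|$.

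\medskip
\noindent\emph{Case 2: equation \eqref{eq:ppr}, with $d\in\{1,4,8,16,\dots\}$.}
Now $1+\eta$ is a uniformizer at any prime $\mu\mid2$ of $L_d$, so
$v_\mu(t_d)=-1$. By Lemma~\ref{lem:red}(c), the projective representation of
$\mathcal A_d$ is ramified at $\mu$. That of $f$ is not, because its level divides
a power of $r$. We take $R_d=R'$.

\medskip
\noindent\emph{Case 3: equation \eqref{eq:coef}.}
Suppose that $A\eta+B$ lies in every prime of $L_d$ above $\ell_0$. Then so does
its complex conjugate $A\eta^{-1}+B$, whence $A^2\equiv B^2\pmod{\ell_0}$. This
contradicts \eqref{eq:hyp}. So $A\eta+B$ is a unit at some $\mu\mid\ell_0$. As
$\ell_0\nmid rAB$, the variety $\mathcal A_d$ has good reduction at $\mu$. The
ramification index of $\mu$ over $K$ is $\varphi(\ell_0^j)$ for some $j\ge0$, which
is prime to $r$ by \eqref{eq:hyp}. By Lemma~\ref{lem:f}(d), the projective
representation of $f$ is still ramified at $\mu$. We take $R_d=R'$.
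\end{proof}

\begin{remark}
Ramification alone would not suffice in Case 1. For most $d$ the number $1+\eta_d$
is a unit, and then $\mathcal A_d$ has good reduction outside $r$, just like $f$.
For $d=3$ this reflects the solution $(\zeta_3,\zeta_3^{-1},-1)$ of
\eqref{eq:ppr}, which exists for every $p>3$.
\end{remark}

For \eqref{eq:rrp}, the role of Proposition~\ref{prop:sep} is played by an
elementary statement.

\begin{prop}\label{prop:rrp}
For each $y\ge1$ there is a set $\mathcal W_y$ of $O(y^4)$ primes with the
following property. Let $p$ be a prime that divides neither $2r$ nor the class
number of $\Q(\zeta)$, and let $(a,b,c)$ be a solution of \eqref{eq:rrp}. If
$\ell=kp+1$ is a prime outside $\mathcal W_y$, with $2r\mid k$ and $k\le y$, then
$\ell\mid abc$.
\end{prop}

\begin{proof}
Put $F(w)=w^r+(1-w)^r$. For a root of unity $\eta\ne-\zeta$, put
\[
 w_\eta=\frac{\eta-\zeta^2}{(1-\zeta)(\eta+\zeta)} .
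\]
This cyclotomic number is fixed by complex conjugation, so it is totally real. Let
$\mathcal W_y$ be the set of primes dividing the norm of a non-zero algebraic
integer of the form
\begin{equation}\label{eq:wendt}
 (1-\zeta)^r(\eta+\zeta)^r\bigl(F(w_\eta)-r^{er}\eta'\bigr),
\end{equation}
where $e\in\{0,1\}$ and $\eta,\eta'$ are $k$-th roots of unity, for some multiple
$k\le y$ of $2r$. There are $O(y^3)$ such numbers. Each has degree at most $y$ and
conjugates of size $O(1)$, so its norm has $O(y)$ prime factors. Thus
$\#\mathcal W_y\ll y^4$.

Now let $e=1$ if $r\mid a+b$, and $e=0$ otherwise. The factors $a+\zeta^jb$ of
$c^p$ are pairwise coprime away from $r$, and for $j\not\equiv0$ they have
valuation $e$ at $1-\zeta$. Hence
\[
 a+\zeta b=\varepsilon(1-\zeta)^e\beta^p,\qquad
 \frac{a^r+b^r}{a+b}=r^ec_1^p,\qquad a+b=r^{-e}c_2^p,
\]
with $\varepsilon\in\Z[\zeta]^\times$, $\beta\in\Z[\zeta]$ and $c_1,c_2\in\Z$. The
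quotient of $\varepsilon(1-\zeta)^e$ by its complex conjugate is a $2r$-th root of
unity, hence a $p$-th power. So, with $w=a/(a+b)$, both
\[
 \frac{a+\zeta b}{a+\zeta^{-1}b}=\frac{w+\zeta(1-w)}{w+\zeta^{-1}(1-w)}
 \qquad\text{and}\qquad r^{-er}F(w)=r^{-er}\,\frac{a^r+b^r}{(a+b)^r}
\]
are $p$-th powers in $\Q(\zeta)$.

Suppose that $\ell\nmid c$. Modulo a prime $\Lambda\mid\ell$ of $\Q(\zeta_k)$,
these two numbers are congruent to $k$-th roots of unity $\eta$ and $\eta'$. The
first congruence reads $(1-\zeta)(\eta+\zeta)w\equiv\eta-\zeta^2$. It forces
$\eta\ne-\zeta$ and $w\equiv w_\eta\pmod\Lambda$. So $\Lambda$ divides
\eqref{eq:wendt}, and since $\ell\notin\mathcal W_y$ we must have
\[
 F(w_\eta)=r^{er}\eta' .
\]
As $r$ is odd, $F$ is positive and strictly convex on $\R$. Therefore $\eta'=1$,
and $F-r^{er}$ has at most two real roots. If $e=1$, this polynomial has degree
$r-1\ge4$ and is irreducible, because its reciprocal is Eisenstein at $r$. It
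cannot have the totally real root $w_\eta$. So $e=0$, the real roots are $0$ and
$1$, and $w\equiv0$ or $1\pmod\ell$. That is, $\ell\mid ab$.
\end{proof}

\subsection{Counting the exponents}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $T$ be large and put
\[
 \delta=(1-\theta)/30,\qquad y=T^\delta,\qquad X=3Ty .
\]
Apply Theorem~\ref{thm:small}, with $\delta/2$ in place of $\delta$, to the moduli
$h=2rp$. For all but $O_\kappa(T/(\log T)^\kappa)$ primes $p\in(T,2T]$, it gives a
prime
\begin{equation}\label{eq:aux}
 \ell=kp+1,\qquad 2r\mid k,\qquad k\le y .
\end{equation}
Let $\mathcal E$ be the set of primes up to $X$ that lie in
\[
 \mathcal E_{\mathrm{cm}}\cup\bigcup_{d\le y}\mathcal E(\mathcal A_d)
 \quad\text{for \eqref{eq:ppr} and \eqref{eq:coef}},\qquad\quad
 \mathcal E_{\mathrm{cm}}\cup\mathcal W_y\quad\text{for \eqref{eq:rrp}}.
\]
By \eqref{eq:cm} and Propositions~\ref{prop:count}, \ref{prop:sep}
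and~\ref{prop:rrp},
\[
 \#\mathcal E\ll y\cdot X/y^3+y^4\ll T^{1-\delta}.
\]

\medskip
\noindent{\bf Claim:} If $p\in\mathcal P(f)\cap(T,2T]$ and $\ell$ is a prime
satisfying \eqref{eq:aux}, then $\ell\in\mathcal E$.

\smallskip
\noindent\emph{Proof of the Claim.} Let $(a,b,c)$ be a solution whose
representation $\rb_\fp$ arises from $f$. We have $\ell\le X$ and $\ell\nmid Np$,
and $\ell$ splits completely in $\Q(\zeta_k)\supset K$. Also $4\sqrt\ell<p$. An
element of $p\Om_K$ whose conjugates all have absolute value less than $p$ is
zero. We apply this to the congruences of Lemma~\ref{lem:f}(b) at the primes
$\lambda\mid\ell$.

If $J$ has multiplicative reduction at $\lambda$, then
$a_\lambda(f)\equiv\pm(\ell+1)\equiv\pm2\pmod{p\Om_K}$. So $a_\lambda(f)=\pm2$ and
$\ell\in\mathcal E_{\mathrm{cm}}$. We may therefore assume that $J$ has good
reduction at $\ell$, in which case
\begin{equation}\label{eq:equal}
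 a_\lambda(f)=a_\lambda(J)\qquad\text{for all }\lambda\mid\ell .
\end{equation}

Suppose that $\ell\mid c$ in the case of \eqref{eq:ppr} or \eqref{eq:coef}, or that
$\ell\mid ab$ in the case of \eqref{eq:rrp}. By Lemma~\ref{lem:red}(b) or by
\eqref{eq:kraus}, the Frey curve reduces to
\[
 Y^2=x(x^r-4u)\qquad\text{or}\qquad Y^2=x^r+u^r,\qquad u\in\F_\ell^\times .
\]
The first curve becomes $Y^2=1-4ux^r$ on inverting $x$. So both are isomorphic to
$Y^2=x^r+1$ over $\F_{\ell^{2r}}$, and the $2r$-th powers of the Frobenius
eigenvalues of $J$ and of $J_{\mathrm{cm}}$ agree. It follows that
$b_\lambda(J)=b_\lambda(J_{\mathrm{cm}})$ for one of the actions of $\Om_K$ on
$J_{\mathrm{cm}}$. By \eqref{eq:equal}, $\ell\in\mathcal E_{\mathrm{cm}}$.

There remains the case $\ell\nmid abc$. For \eqref{eq:rrp},
Proposition~\ref{prop:rrp} gives $\ell\in\mathcal W_y$. For \eqref{eq:ppr} and
\eqref{eq:coef}, let $d$ be the order of $(a/b)^p$ in $\F_\ell^\times$. Then
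$d\mid k$, and $d\ne2$ in the case of \eqref{eq:ppr} because $\ell\nmid c$. There
is a prime $\mu$ of $L_d$ of norm $\ell$ with $\eta_d\equiv(a/b)^p\pmod\mu$. Thus
$t_d\equiv t\pmod\mu$, and both $t$ and $1-t$ are units at $\mu$. With
$\lambda=\mu\cap K$, Lemma~\ref{lem:red}(a) and \eqref{eq:equal} give
\[
 a_\mu(\mathcal A_d)=a_\lambda(J)=a_\lambda(f)=a_\mu(f).
\]
So $\ell\in\mathcal E(\mathcal A_d)$, which proves the Claim.

\medskip
Since $X<T^2$, a prime $\ell\le X$ is congruent to $1$ modulo at most one prime
$p>T$. Hence
\[
 \#\bigl(\mathcal P(f)\cap(T,2T]\bigr)\ll_\kappa T^{1-\delta}+T/(\log T)^\kappa .
\]
Summing over dyadic intervals proves the theorem, and with it
Theorem~\ref{thm:B}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

A finite union of negligible sets is negligible. So Theorems~\ref{thm:lower}
and~\ref{thm:key} give the following statement, which assumes no conjecture.

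\begin{prop}\label{prop:small-image}
For each of the three equations and almost all primes $p$, no solution has a
representation $\rb_\fp$ with large image.
\end{prop}

It remains to show that the image is large for all large $p$. As observed in
\cite[\S4]{CPV}, Conjecture~\ref{conj} cannot be applied directly to $J$, which
need not be absolutely simple. Following that paper, we apply it to a simple
factor. The next lemma is a version of \cite[Lemma~4.1 and Proposition~4.2]{CPV}.

\begin{lemma}\label{lem:block}
Consider \eqref{eq:ppr} or \eqref{eq:rrp}. There is a number field
$\mathcal M\supset K$, depending only on $r$, such that the variety $J$ of any
solution is isogenous over $\mathcal M$ to a power of an abelian variety
$\mathcal B/\mathcal M$ with
\[
 \End_{\mathcal M}(\mathcal B)\otimes\Q
 =\End_{\overline\Q}(\mathcal B)\otimes\Q=H\subset K,
 \qquad \dim\mathcal B=[H:\Q].
\]
Moreover
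$\rho_{J,\fp}|_{G_{\mathcal M}}\simeq\rho_{\mathcal B,\fp\cap H}\otimes K_\fp$.
\end{lemma}

\begin{proof}
First, $J$ has a prime of multiplicative reduction. For \eqref{eq:ppr},
Mih\u{a}ilescu's theorem \cite{Mih} shows that neither $a$ nor $b$ is $\pm1$. They
are coprime, so $ab$ has a prime factor other than $r$. For \eqref{eq:rrp}, since
$|ab|>1$ and $r\ge5$, Zsigmondy's theorem shows that $a^r+b^r$ has a prime factor
congruent to $1$ modulo $r$.

The field of definition over $K$ of all the endomorphisms of $J$ is contained in
$K(J[3])$ \cite{Silverberg}, so it has bounded degree. It is unramified wherever
$J$ is semistable \cite{Ribet}, hence outside $N$. By Hermite's theorem there are
finitely many such fields. Let $\mathcal M$ be their compositum.

The semisimple algebra $E=\End_{\mathcal M}(J)\otimes\Q$ acts faithfully on the
space $V$ of rational cocharacters of the torus at a multiplicative prime. As
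$\dim_\Q V=g$, the space $V$ is a line over $K$. The centre $H$ of $E$ commutes
with $K$, so it is a subfield of $K$, and $E$ is central simple over $H$. Put
$n=[K:H]$. Since $E$ contains the field $K$, we have $\dim_HE\ge n^2$. Since also
$E\subset\End_H(V)$, it follows that $E=\End_H(V)\simeq M_n(H)$. Thus $J$ is
isogenous over $\mathcal M$ to $\mathcal B^n$, with $\mathcal B$ as stated. The
rational Tate module of $J$ is that of $\mathcal B$ tensored over $H$ with
$V\simeq K$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $p>3$ exceed the constants $C(\mathcal M,H)$ of Conjecture~\ref{conj} for all
subfields $H\subset K$, and suppose that \eqref{eq:ppr} or \eqref{eq:rrp} has a
solution. By Lemma~\ref{lem:block} and the conjecture applied to $\mathcal B$, the
representation $\rb_\fp$ has large image. By Proposition~\ref{prop:small-image},
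$p$ belongs to a negligible set.
\end{proof}

For \eqref{eq:coef}, the primes dividing the coefficients take the place of the
conjecture. The irreducibility argument below is the standard one; compare
\cite{FS,BCDF17}.

\begin{lemma}\label{lem:large}
For all sufficiently large $p$, the representation $\rb_\fp$ of any solution of
\eqref{eq:coef} has large image.
\end{lemma}

\begin{proof}
Suppose that $\rb_\fp$ is not absolutely irreducible. Being odd, it is then
reducible over $\F_\fp$. Let $\psi\colon G_K\to\F_\fp^\times$ be a constituent. The
variety $J$ is semistable over $K(J[12])$, so there is an even integer $n$,
depending only on $r$, such that $\psi^n$ is unramified outside $p$. At the primes
above $p$, which are unramified in $K$, the representation $\rb_\fp$ is finite.
Raynaud's classification \cite{Raynaud} and class field theory give integers
$s_\sigma\in\{0,1\}$ such that
\[
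 \psi^n\bigl((\alpha)\bigr)\equiv\prod_{\sigma\in\Gal(K/\Q)}
 \sigma(\alpha)^{ns_\sigma}\pmod\fp
\]
for all $\alpha\in K^\times$ prime to $p$. For each non-constant tuple
$(s_\sigma)$, Dirichlet's theorem gives a unit $\alpha$ for which the product is
not $1$. So the tuple is constant when $p$ is large.

Let $\lambda\mid\ell_0$, let $h_K$ be the class number of $K$, and take for
$\alpha$ a generator of $\lambda^{h_K}$. By Lemma~\ref{lem:red}(c), $J$ has
potentially good reduction at $\lambda$. So the value of $\psi$ at a Frobenius
element is the reduction of an algebraic integer $\beta$ of degree at most $2g$,
all of whose conjugates have absolute value $\sqrt{\Nm\lambda}$
\cite[Theorem~3]{ST}. Modulo a prime above $p$ we get
$\beta^{nh_K}\equiv1$ or $\beta^{nh_K}\equiv\Nm\lambda^{nh_K}$. Neither can be an
equality, and there are finitely many possible $\beta$. This bounds $p$.

So $\rb_\fp$ is absolutely irreducible for large $p$. Let $\ell_1\ne r$ be a prime
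dividing $AB$. At a prime of $K$ above $\ell_1$, one of $t$ and $1-t$ has positive
valuation congruent to $v_{\ell_1}(AB)$ modulo $p$. By Lemma~\ref{lem:red}(d), for
large $p$ the image of $\rb_\fp$ contains an element of order $p$. By Dickson's
classification, it contains a conjugate of $\SL_2(\F_p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
In a trivial primitive solution, two of the three terms would equal $\pm1$. This is
impossible because $|C|>1$ and $|AB|>1$. Non-trivial primitive solutions are
excluded for almost all $p$ by Lemma~\ref{lem:large} and
Proposition~\ref{prop:small-image}.
\end{proof}

\end{document}
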